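\documentclass{amsproc}
\usepackage{a4wide,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Os}{\mathbb{O}_s}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gs}{\mathrm{G}_2^*}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sk}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Stable forms and pseudo-Riemannian space forms of signature $(4,2)$ and $(8,6)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no closed, geodesically complete pseudo-Riemannian manifold of signature $(4,2)$ or $(8,6)$ has constant non-zero curvature. Together with earlier work, this settles Kobayashi's space form conjecture up to dimension nine. In signature $(4,2)$ the obstruction comes from an exterior differential system for a stable three-form: a nearly parallel $\Gs$-manifold contains no closed definite four-manifold. A counting argument extends the result to all signatures $(p,p-2)$ with $p\ge4$ even.
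\end{abstract}

\maketitle

\section{Introduction}

The space form problem asks in which signatures there are closed, complete pseudo-Riemannian manifolds of constant non-zero curvature. After rescaling the metric by a constant of either sign, the model is the quadric
\[
\bH^{p,q}=\{x\in\bR^{p,q+1}\mid \sk xx=-1\}
\]
of curvature $-1$, with $p$ positive and $q$ negative directions. A \emph{compact quotient} is a quotient by a subgroup of $\OO(p,q+1)$ acting properly discontinuously and cocompactly. For $p,q\ge1$, compact quotients are known to exist when $(p,q)$ is $(2m,1)$, $(4m,3)$ or $(8,7)$, see \cite{Ku,KY}. Kobayashi's space form conjecture \cite{Ko2,KY} asserts that this list is complete.

The case $p\le q$ was excluded by Calabi, Markus and Wolf \cite{CM,Wo}. Kulkarni \cite{Ku} excluded the case that $p$ and $q$ are both odd, and Benoist \cite{Be} the case that $p=q+1$ is odd. Tholozan \cite{Th} and Morita \cite{Mo} showed that $p$ has to be even. The strongest result we know of is due to Kassel, Morita and Tholozan \cite{KMT}: if $\bH^{p,q}$ has a compact quotient, then
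\begin{equation}\label{KMT}
2^{s(q)} \text{ divides } p,\qquad\text{where } s(q)=\#\{0<i\le q\mid i\equiv0,1,2,4 \bmod 8\}.
\end{equation}
The first space left undecided by these results is the six-dimensional space $\bH^{4,2}$. On the line $q=p-2$, the only other one is $\bH^{8,6}$.

The space $\bH^{4,2}=\Gs/\SU(2,1)$ is also the basic example of a nearly pseudo-K\"ahler six-manifold. Sch\"afer and Schulte-Hengesbach \cite{SS} proved that nearly pseudo-K\"ahler six-manifolds of non-zero type are characterised by the exterior system
\begin{equation}\label{NK}
d\omega=3\psi^+,\qquad d\psi^-=\nu\,\omega\wedge\omega,\qquad \nu\in\bR\setminus\{0\},
\end{equation}
for stable forms $\omega$ and $\psi^\pm$. They used it to classify the left-invariant structures on $\SL(2,\bR)\times\SL(2,\bR)$, a group which does have compact quotients.

We use the same system as an obstruction. It says that $\omega\wedge\omega$ is exact, with a primitive that is invariant under all automorphisms. In indefinite signature, this four-form vanishes on no definite four-plane. Hence no group of automorphisms acts properly and cocompactly on a definite four-manifold. An arbitrary subgroup of $\OO(4,3)$ does not preserve the forms in \eqref{NK}. However, in the spin representation the whole group $\Spin_0(4,3)$ preserves a stable three-form $\varphi$ on $\bH^{4,3}$, and the equation $d\varphi=4*\varphi$ can take the place of \eqref{NK}.

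Our main result is that $\bH^{4,2}$ and $\bH^{8,6}$ have no compact quotients. To our knowledge both cases were open. It follows that the space form conjecture holds for $p+q\le9$ and for $p-q\le2$. We do not prove the conjecture in general, and the first case that remains is $\bH^{8,2}$.

Section \ref{prelim} collects the notation and two theorems on Anosov subgroups that we quote. Section \ref{definite} derives the obstruction from the exterior systems. The pointwise inequalities used there are reverse calibration inequalities of the kind studied by Mealy \cite{Me}, and the argument is related to Gray's theorem \cite{Gr} that $S^6$ has no four-dimensional almost complex submanifold. Exact invariant forms have been used against compact quotients in \cite{KO,BL,Mo}. In our case the form lives on a different homogeneous space from the one whose quotients are studied.

In section \ref{mainsection} we prove the main results. The first step is the theorem of Kassel and Tholozan \cite{KT} that a group defining a compact quotient of $\bH^{p,q}$ is Anosov, for which we include a proof. We then treat signature $(4,2)$ by means of section \ref{definite}. For signature $(8,6)$ we have no suitable stable form, and we compare two estimates for a sum over the group instead. This second argument works for all signatures $(p,p-2)$ with $p\ge4$ even, so it also gives an independent proof for $p=4$. It is close in spirit to the estimates of critical exponents in \cite{PSW}, and it uses a parity phenomenon which also underlies Benoist's result.

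\section{Preliminaries}\label{prelim}

\subsection{Pseudo-hyperbolic spaces and singular values}

In a signature, the first entry counts the positive directions. We put $n=q+1$ and assume $p\ge n\ge2$. Write $V=\bR^{p,n}=V^+\oplus V^-$ with orthonormal bases $e_i^\pm$ of the two definite summands. Let $\theta$ be the involution which equals $\pm1$ on $V^\pm$. Then $|x|^2=\sk{\theta x}{x}$ defines a Euclidean norm, which is invariant under $K=\OO(p)\times\OO(n)$.

For $1\le i\le n$, the vectors $f_{\pm i}=(e_i^+\pm e_i^-)/\sqrt2$ are null and satisfy $\sk{f_i}{f_{-j}}=\delta_{ij}$. Their common orthogonal complement $W\subset V^+$ has dimension $p-n$. Every $\gamma\in\OO(p,n)$ has a Cartan decomposition
\begin{equation}\label{cartan}
\gamma=\kappa a\kappa',\qquad \kappa,\kappa'\in K,\qquad af_{\pm i}=e^{\pm\mu_i}f_{\pm i},\qquad a|_W=\mathrm{id},
\end{equation}
with uniquely determined numbers $\mu_1(\gamma)\ge\dots\ge\mu_n(\gamma)\ge0$. We set $\mu_{n+1}=0$ if $p>n$, and
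\[
\sigma(\gamma)=\mu_1(\gamma)+\dots+\mu_n(\gamma),\qquad U_k(\gamma)=\kappa\,\mathrm{span}(f_1,\dots,f_k).
\]
The isotropic subspace $U_k(\gamma)$ is independent of the decomposition if $\mu_k>\mu_{k+1}$.

\begin{lemma}\label{elementary}
Let $\gamma\in\OO(p,n)$ be decomposed as in \eqref{cartan}.
\begin{enumerate}
\item[(i)] For $x\in V$, the Euclidean distance from $\gamma x$ to $U_n(\gamma)$ is at most $|x|$.
\item[(ii)] If $\sk xx\le-1$, then $|\gamma x|\ge e^{\mu_n}/(2|x|)$.
\item[(iii)] There is $x\in\bH^{p,q}$ with $|x|=1$ and $|\gamma x|\le e^{\mu_n}$.
\item[(iv)] For $u\in V$ and $y\in U_n(\gamma)$ we have $|\sk uy|\le e^{-\mu_n}|\gamma^{-1}u|\,|y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\kappa'x=\sum x_if_i+w+\sum x_{-i}f_{-i}$ with $w\in W$. The map $a$ does not expand the last two summands, which gives (i). For (ii), put $x'=(x_1,\dots,x_n)$. Then
\[
-1\ge\sk xx=2\sum x_ix_{-i}+|w|^2\ge-2|x'|\,|x|,
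\]
and $|\gamma x|\ge e^{\mu_n}|x'|$. For (iii), take $x=\kappa'^{-1}e_n^-$. Finally, (iv) follows from $\sk uy=\sk{\gamma^{-1}u}{\gamma^{-1}y}$ and $|\gamma^{-1}y|\le e^{-\mu_n}|y|$.
\end{proof}

If $q\ge2$, then $\bH^{p,q}\cong\bR^p\times S^q$ is simply connected. In this case every connected, complete manifold of signature $(p,q)$ and curvature $-1$ is a quotient of $\bH^{p,q}$ by a subgroup of $\OO(p,n)$ acting freely and properly discontinuously \cite{Wo}.

\subsection{Anosov subgroups}

Let $\Gamma\subset\OO(p,n)$ be finitely generated, with word length $|\gamma|$. Let $k\le n$ and $k<p$. We call $\Gamma$ \emph{$k$-Anosov} if there are $c,C>0$ such that
\[
\mu_k(\gamma)-\mu_{k+1}(\gamma)\ge c|\gamma|-C\qquad\text{for all }\gamma\in\Gamma.
\]
By the following theorem, this agrees with the usual definition. See also \cite{GGKW}.

\begin{theorem}[\cite{KLP,BPS}]\label{anosov}
A $k$-Anosov subgroup $\Gamma$ is word hyperbolic. There is a continuous equivariant map $x\mapsto L_x$ from its Gromov boundary $\partial\Gamma$ to the space of isotropic $k$-planes with the following properties.
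\begin{enumerate}
\item[(i)] If $x\ne y$, then $L_x\cap L_y^\perp=0$. In particular, $L_x\cap L_y=0$.
\item[(ii)] If $\gamma_j\in\Gamma$ converges to $x\in\partial\Gamma$, then $U_k(\gamma_j)$ converges to $L_x$.
\end{enumerate}
\end{theorem}

The next theorem is due to Seppi, Smith and Toulisse. It is needed in Proposition \ref{spinor} only. The submanifold in the statement is the complete maximal submanifold bounded by the limit set.

\begin{theorem}[\cite{SST}]\label{maximal}
Let $\Gamma\subset\OO(p,n)$ be $1$-Anosov with $\partial\Gamma$ homeomorphic to $S^{p-1}$. Suppose that for any three distinct points $x,y,z\in\partial\Gamma$ the space $L_x+L_y+L_z$ has signature $(2,1)$. Then $\Gamma$ preserves a smooth, positive definite, $p$-dimensional submanifold of $\bH^{p,n-1}/\{\pm1\}$ and acts on it properly discontinuously and cocompactly.
\end{theorem}

\subsection{Stable three-forms in dimension seven and the spin representation}\label{stable}

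We recall some standard facts from \cite{Br,Ha,Ka}. Let $\Os$ be the algebra of split octonions and $h$ its multiplicative scalar product of signature $(4,4)$. On the imaginary part $\operatorname{Im}\Os$, the signature is $(3,4)$. The three-form
\[
\varphi_0(a,b,c)=h(ab,c)=h(a\times b,c),\qquad a,b,c\in\operatorname{Im}\Os,
\]
is stable, which means that its orbit under the general linear group is open. Its stabiliser is the split group $\Gs$, so it determines $h$ and an orientation. The cross product $a\times b$ is orthogonal to $a$ and $b$, and
\begin{equation}\label{cross}
h(a\times b,a\times b)=h(a,a)h(b,b)-h(a,b)^2 .
\end{equation}
A three-form $\varphi$ on a seven-manifold is a \emph{nearly parallel $\Gs$-structure} if it is pointwise equivalent to $\varphi_0$ and satisfies
\begin{equation}\label{NP}
d\varphi=\lambda*\varphi,\qquad\lambda\in\bR\setminus\{0\}.
\end{equation}

We identify $\bR^{4,3}$ with $(\operatorname{Im}\Os,-h)$ and $\bR^{4,4}$ with $(\Os,-h)$. Left multiplication by imaginary octonions is a Clifford multiplication. It defines the spin representation
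\[
\Spin_0(4,3)\subset\OO(4,4)
\]
of the connected double cover of $\SO_0(4,3)$. This group acts transitively on $\bH^{4,3}=\{s\mid h(s,s)=1\}$. For a suitable choice of orientation, it preserves the four-form
\[
\Phi=e^0\wedge\varphi_0+*\varphi_0,\qquad e^0=h(1,\cdot).
\]

Let $E$ be the Euler vector field of $\Os$ and let $\varphi$ be the restriction of $E\lrcorner\,\Phi$ to $\bH^{4,3}$. Since $\Phi$ has constant coefficients, $d(E\lrcorner\,\Phi)=4\Phi$. At the point $1$, the forms $\varphi$ and $\Phi|_{\bH^{4,3}}$ are $\varphi_0$ and $*\varphi_0$. By transitivity, $\varphi$ is an invariant nearly parallel $\Gs$-structure with $d\varphi=4*\varphi$ and metric $h$. It descends to $\bH^{4,3}/\{\pm1\}$, because $-1$ preserves $E$ and $\Phi$.

We need two more properties of the spin representation. Firstly, its weights are $\frac12(\pm\mu_1\pm\mu_2\pm\mu_3)$. Choose the Euclidean norm on $\bR^{4,4}$ invariant under the preimage of $\SO(4)\times\SO(3)$. Then a lift $\tilde\gamma$ of $\gamma\in\SO_0(4,3)$ satisfies
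\begin{equation}\label{gap}
\mu_1(\tilde\gamma)-\mu_2(\tilde\gamma)=\mu_3(\gamma).
\end{equation}
Secondly, left multiplication by an imaginary octonion $v$ with $h(v,v)=-1$ normalises $\Spin_0(4,3)$ and transforms $h$ into $-h$.

\section{Definite four-manifolds in nearly pseudo-K\"ahler and nearly parallel $\Gs$-manifolds}\label{definite}

\subsection{Consequences of the exterior systems}

The two geometries can be treated simultaneously. In both cases we choose the sign of the metric $h$ such that there are four negative directions.

\begin{lemma}\label{reverse}
Let $h$ be a scalar product of signature $(m-4,4)$ on $\bR^m$. Let $\alpha$ be either the fundamental two-form $\omega=h(\cdot,J\cdot)$ of an orthogonal complex structure, where $m=6$, or the three-form $\varphi_0$, where $m=7$. If $v_1,\dots,v_4$ is an orthonormal basis of a definite four-plane $P$, then
\[
|(*\alpha)(v_1,v_2,v_3,v_4)|\ge1 .
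\]
\end{lemma}

\begin{proof}
Since $m-4<4$, the plane $P$ is negative definite and $P^\perp$ is positive definite. Up to sign, the number in question is the value of $\alpha$ on an orthonormal basis of $P^\perp$.

For $m=6$, let $a,b$ be such a basis. Then $a$ and $Jb$ are positive unit vectors in $b^\perp$, which has signature $(1,4)$. The reverse Cauchy--Schwarz inequality gives $|\omega(a,b)|=|h(a,Jb)|\ge1$.

For $m=7$, let $a,b,c$ be such a basis. By \eqref{cross}, both $a\times b$ and $c$ are positive unit vectors in $\{a,b\}^\perp$, which again has signature $(1,4)$. Hence $|\varphi_0(a,b,c)|=|h(a\times b,c)|\ge1$.
\end{proof}

\begin{theorem}\label{noclosed}
Let $N$ be a nearly pseudo-K\"ahler six-manifold of non-zero type with indefinite metric, or a nearly parallel $\Gs$-manifold. Let $M\subset N$ be a four-dimensional submanifold with definite induced metric. If a group $\Gamma$ of automorphisms of $N$ preserves $M$ and acts on it freely and properly discontinuously, then $\Gamma\backslash M$ is not a closed manifold. In particular, $M$ itself is not closed.
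\end{theorem}

\begin{proof}
In dimension six, put $\beta=\psi^-$ and note that $\omega\wedge\omega=\pm2*\omega$. In dimension seven, put $\beta=\varphi$. In both cases $\beta$ is invariant under $\Gamma$, so its restriction to $M$ descends to $\Gamma\backslash M$. By \eqref{NK} or \eqref{NP} and Lemma \ref{reverse}, the four-form $d\beta$ vanishes nowhere on $\Gamma\backslash M$. It is therefore an exact volume form, which cannot exist on a closed manifold by Stokes' theorem.
\end{proof}

\subsection{Consequences for discrete subgroups of $\Spin_0(4,3)$}

\begin{Prop}\label{spinor}
No subgroup of $\Spin_0(4,3)$ is $1$-Anosov in $\OO(4,4)$ with boundary homeomorphic to $S^3$.
\end{Prop}

\begin{proof}
Assume that $\Gamma$ is such a subgroup. By Selberg's lemma we may suppose that it is torsion-free. For distinct $x,y,z\in\partial\Gamma$, choose generators $s_x,s_y,s_z$ of the null lines $L_x,L_y,L_z$. Their Gram determinant is
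\[
2\sk{s_x}{s_y}\sk{s_y}{s_z}\sk{s_z}{s_x}.
\]
It is non-zero by Theorem \ref{anosov}(i), and its sign does not depend on the generators. The space of triples of distinct points of $S^3$ is connected, so the sign is constant, as in \cite{DGK}. Conjugating $\Gamma$ by the left multiplication with $v$ from section \ref{stable} reverses the sign. We may thus assume that it is negative. This means that $L_x+L_y+L_z$ has signature $(2,1)$.

By Theorem \ref{maximal}, the group $\Gamma$ acts properly discontinuously and cocompactly on a definite four-manifold $M\subset\bH^{4,3}/\{\pm1\}$. The action is free, since $\Gamma$ is torsion-free. As $\Gamma$ preserves the nearly parallel $\Gs$-structure of section \ref{stable}, this contradicts Theorem \ref{noclosed}.
\end{proof}

\section{Compact quotients of $\bH^{4,2}$ and $\bH^{8,6}$}\label{mainsection}

\subsection{A dynamical prerequisite}

The Anosov property in the following proposition is a special case of the sharpness theorem of Kassel and Tholozan \cite{KT}. For the quadrics it has a short proof.

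\begin{Prop}\label{sharp}
Let $p>n\ge2$ and let $\Gamma\subset\OO(p,n)$ act properly discontinuously and cocompactly on $\bH^{p,n-1}$. Then $\Gamma$ is finitely generated, and there are $c,C>0$ such that
\begin{equation}\label{linear}
\mu_n(\gamma)\ge c|\gamma|-C\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
Thus $\Gamma$ is $n$-Anosov. Moreover, $\partial\Gamma$ is homeomorphic to $S^{p-1}$.
\end{Prop}

\begin{proof}
Let $g$ be the pseudo-Riemannian metric of $\bH=\bH^{p,n-1}$. Since the action is proper, there is a $\Gamma$-invariant Riemannian metric on $\bH$. We denote its norm by $\|\cdot\|$ and its distance by $d$. By cocompactness, there is $c_1>0$ such that $\|\alpha\|^2\ge c_1|g(\alpha,\alpha)|$ for all covectors $\alpha$.

Consider the proper function $Q(x)=|x|^2\ge1$ on $\bH$ and put $f=\log Q$. The $g$-gradient of $Q$ is $2(\theta x+Qx)$, and $\sk{\theta x+Qx}{\theta x+Qx}=Q^2-1$. Therefore
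\[
g(df,df)=4(1-Q^{-2}),
\]
and $\|df\|\ge\sqrt{3c_1}$ outside the compact set $B=\{Q\le2\}$. Starting at $x$, follow the negative Riemannian gradient of $f$ with unit speed. This curve stays in a compact sublevel set of $f$, and $f$ decreases along it at rate at least $\sqrt{3c_1}$ until $B$ is reached. Hence
\[
d(x,B)\le f(x)/\sqrt{3c_1}\qquad\text{for all }x\in\bH .
\]
By Lemma \ref{elementary}(iii), the set $\gamma B$ contains a point at which $f\le2\mu_n(\gamma)$. Thus $d(\gamma B,B)\le2\mu_n(\gamma)/\sqrt{3c_1}$. By the \v{S}varc--Milnor lemma, $\Gamma$ is finitely generated and $|\gamma|$ is bounded by an affine function of $d(\gamma B,B)$. This proves \eqref{linear}.

Now apply Theorem \ref{anosov} with $k=n$. Each isotropic $n$-plane $L_x$ projects isomorphically onto $V^-$. Fix a unit vector $e\in V^-$. For $x\in\partial\Gamma$ there is a unique $b(x)\in V^+$ with $b(x)+e\in L_x$, and $b(x)$ is a unit vector. The map $b:\partial\Gamma\to S^{p-1}$ is continuous, and it is injective by Theorem \ref{anosov}(i).

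To see that it is surjective, let $b_0\in V^+$ be a unit vector. By cocompactness we can write
\[
z_j:=\sinh(j)\,b_0+\cosh(j)\,e=\gamma_jy_j,\qquad j\in\mathbb N,
\]
with $\gamma_j\in\Gamma$ and a bounded sequence $y_j\in\bH$. Since $|z_j|\to\infty$, a subsequence of $\gamma_j$ converges to some $x\in\partial\Gamma$. By Lemma \ref{elementary}(i), the distance from $z_j$ to $U_n(\gamma_j)$ is bounded. Dividing by $\cosh(j)$ and using Theorem \ref{anosov}(ii), we obtain $b_0+e\in L_x$. As $\partial\Gamma$ is compact, $b$ is a homeomorphism.
\end{proof}

\subsection{Proof of the non-existence result in dimension six}

\begin{theorem}\label{main}
The space $\bH^{4,2}$ has no compact quotient.
\end{theorem}

\begin{proof}
Assume that $\Gamma\subset\OO(4,3)$ acts properly discontinuously and cocompactly. After passing to a subgroup of finite index, $\Gamma$ lies in $\SO_0(4,3)$. By Proposition \ref{sharp}, we have $\mu_3(\gamma)\ge c|\gamma|-C$ and $\partial\Gamma\cong S^3$.

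Let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\Spin_0(4,3)$. The projection $\tilde\Gamma\to\Gamma$ has kernel $\{\pm1\}$ and is a quasi-isometry. Hence $\partial\tilde\Gamma\cong S^3$, and \eqref{gap} shows that $\tilde\Gamma$ is $1$-Anosov in $\OO(4,4)$. This contradicts Proposition \ref{spinor}.
\end{proof}

In particular, the nearly pseudo-K\"ahler space $\Gs/\SU(2,1)$ has no compact quotient, in contrast with $\SL(2,\bR)\times\SL(2,\bR)$.

\subsection{Extension to signature $(p,p-2)$}

The following theorem contains the case of signature $(8,6)$. Its proof uses neither Theorem \ref{maximal} nor section \ref{definite}.

\begin{theorem}\label{main2}
For even $p\ge4$, the space $\bH^{p,p-2}$ has no compact quotient.
\end{theorem}

\begin{proof}
Put $n=p-1$, which is odd. Assume that $\Gamma\subset\OO(n+1,n)$ acts properly discontinuously and cocompactly on $\bH^{p,n-1}$. By Proposition \ref{sharp}, it is $n$-Anosov. We estimate the sums
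\[
Z(t)=\sum_{\gamma\in\Gamma,\ |\gamma|\le t}e^{-\sigma(\gamma)}
\]
from below, using the action on timelike vectors, and from above, using the action on spacelike vectors. This is done in four lemmas. We write $\vol$ for the Lebesgue measure of $V$, which is invariant under $\Gamma$. The letters $c$ and $C$, with or without indices, denote positive constants depending only on $\Gamma$ and its generating set.

\begin{lemma}\label{lower}
There is $C_1$ such that $Z(C_1\log R)\ge cR^{p-2}$ for all $R\ge2$.
\end{lemma}

\begin{proof}
Let $D=\{x\in V\mid-2\le\sk xx\le-1\}$ and $B_R=\{x\in V\mid |x|\le R\}$. For each $x^+\in V^+$ with $R/4\le|x^+|\le R/2$, consider the shell of all $x^-\in V^-$ with
\[
|x^+|^2+1\le|x^-|^2\le|x^+|^2+2 .
\]
Its $n$-dimensional volume is at least $cR^{n-2}$, and $x^++x^-\in D\cap B_R$. Consequently,
\begin{equation}\label{shell}
\vol(D\cap B_R)\ge cR^{p+n-2}.
\end{equation}

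By cocompactness, $D=\Gamma\Omega$ for a compact set $\Omega\subset D$. Choose $r$ with $\Omega\subset B_r$. If $\gamma\Omega$ meets $B_R$, then $e^{\mu_n(\gamma)}\le2rR$ by Lemma \ref{elementary}(ii). By \eqref{linear}, this implies $|\gamma|\le C_1\log R$.

Let $x\in\Omega$ with $|\gamma x|\le R$, and use the coordinates of $\kappa'x$ from the proof of Lemma \ref{elementary}. Then $|x_i|\le Re^{-\mu_i(\gamma)}$ for $1\le i\le n$, while the other $p$ coordinates are bounded by $r$. Thus
\[
\vol(\gamma\Omega\cap B_R)=\vol(\Omega\cap\gamma^{-1}B_R)\le(2r)^p(2R)^ne^{-\sigma(\gamma)}.
\]
Summing over $\gamma$ and comparing with \eqref{shell} proves the lemma.
\end{proof}

The next lemma is the point where we use that $p=n+1$ and that $n$ is odd.

\begin{lemma}\label{parity}
Let $u\in V$ be non-zero with $\sk uu\ge0$. Then $u$ is orthogonal to $L_x$ for at most two points $x\in\partial\Gamma$.
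\end{lemma}

\begin{proof}
If $u$ is null and orthogonal to $L_x$, then $u\in L_x$, because $L_x$ is maximal isotropic. By Theorem \ref{anosov}(i), this holds for at most one $x$.

If $u$ is spacelike, then $u^\perp$ has signature $(n,n)$. Suppose that it contains $L_x$, $L_y$ and $L_z$ for three distinct points. These spaces are pairwise complementary in $u^\perp$. So $L_z$ is the graph of an isomorphism $T:L_x\to L_y$, and $\sk{\cdot}{T\cdot}$ is a non-degenerate bilinear form on $L_x$. This form is skew-symmetric, because all three spaces are isotropic. That is impossible in odd dimension.
\end{proof}

We put
\[
F=\{u\in V\mid\sk uu\ge1,\ |u|\le4\},\qquad A(u)=\{\gamma\in\Gamma\mid\gamma^{-1}u\in F\}.
\]
Note that $A(g^{-1}u)=g^{-1}A(u)$ for $g\in\Gamma$. Let $d_\Gamma$ be the left-invariant word metric and let
\[
(\gamma\,|\,\gamma')_g=\tfrac12\bigl(d_\Gamma(g,\gamma)+d_\Gamma(g,\gamma')-d_\Gamma(\gamma,\gamma')\bigr)
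\]
be the Gromov product. We show that any three elements of $A(u)$ are almost aligned.

\begin{lemma}\label{tripod}
There is an integer $\ell$ such that for all $u\in V$ and all $\gamma_1,\gamma_2,\gamma_3\in A(u)$, one of the numbers
\[
(\gamma_2\,|\,\gamma_3)_{\gamma_1},\qquad(\gamma_1\,|\,\gamma_3)_{\gamma_2},\qquad(\gamma_1\,|\,\gamma_2)_{\gamma_3}
\]
is at most $\ell$.
\end{lemma}

\begin{proof}
Otherwise there are sequences $u_m$ and $\gamma_{1,m},\gamma_{2,m},\gamma_{3,m}\in A(u_m)$ for which all three numbers tend to infinity. Since $\Gamma$ is hyperbolic, there is $\delta$ such that every geodesic triangle in its Cayley graph has all three sides within distance $\delta$ of some group element. After translating each triple and the corresponding $u_m$, this element is the identity. Then
\[
(\gamma_{i,m}\,|\,\gamma_{j,m})_1\le\delta\qquad\text{for }i\ne j .
\]
The Gromov product is $1$-Lipschitz in its base point, so $|\gamma_{i,m}|\to\infty$ for $i=1,2,3$. Along a subsequence, $\gamma_{i,m}$ converges to a point $x_i\in\partial\Gamma$. The bound on the Gromov products shows that $x_1,x_2,x_3$ are distinct.

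As $A(u_m)$ is not empty, we have $|u_m|^2\ge\sk{u_m}{u_m}\ge1$. Along a further subsequence, $u_m/|u_m|$ converges to a non-zero vector $u$ with $\sk uu\ge0$. By Lemma \ref{elementary}(iv),
\[
|\sk{u_m}{y}|\le4e^{-\mu_n(\gamma_{i,m})}|y|\qquad\text{for all }y\in U_n(\gamma_{i,m}).
\]
The exponential factor tends to zero by \eqref{linear}. Theorem \ref{anosov}(ii) now shows that $u$ is orthogonal to $L_{x_1}$, $L_{x_2}$ and $L_{x_3}$. This contradicts Lemma \ref{parity}.
\end{proof}

\begin{lemma}\label{upper}
We have $Z(t)\le C(t+1)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $N(j)$ be the number of elements of $\Gamma$ of length at most $j$. We claim that
\begin{equation}\label{count}
\#\{\gamma\in A(u)\mid|\gamma|=k\}\le N(\ell+1)\,N(2\ell)\qquad\text{for all }u\in F\text{ and all }k .
\end{equation}
This is clear for $k\le\ell$. For $k>\ell$, choose a shortest word for each element of length $k$. Suppose that the words of $\gamma,\gamma'\in A(u)$ have the same first $\ell+1$ letters. Then $(\gamma\,|\,\gamma')_1\ge\ell+1$. Since $u\in F$, the identity belongs to $A(u)$, and we can apply Lemma \ref{tripod} to $1,\gamma,\gamma'$. The other two Gromov products are both equal to $\frac12d_\Gamma(\gamma,\gamma')$. Hence $d_\Gamma(\gamma,\gamma')\le2\ell$, and \eqref{count} follows.

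Next, decompose $\gamma$ as in \eqref{cartan} and let $w$ be a unit vector spanning $W$. Consider the vectors
\[
u=\kappa\Bigl(\sum_{i=1}^ny_if_i+\tau w+\sum_{i=1}^ny_{-i}f_{-i}\Bigr),\qquad|y_i|\le\frac1{\sqrt n},\quad2\le\tau\le3,\quad|y_{-i}|\le\frac{e^{-\mu_i(\gamma)}}{\sqrt n}.
\]
They satisfy $\sk uu\ge4-2$, as well as $|u|^2\le11$ and $|\gamma^{-1}u|^2\le11$. Thus they lie in $F\cap\gamma F$, and
\[
\vol(F\cap\gamma F)\ge(4/n)^ne^{-\sigma(\gamma)}.
\]
Together with \eqref{count}, this gives
\[
(4/n)^n\sum_{|\gamma|=k}e^{-\sigma(\gamma)}\le\int_F\#\{\gamma\in A(u)\mid|\gamma|=k\}\,du\le N(\ell+1)\,N(2\ell)\vol(F).
\]
The lemma follows by summing over $k\le t$.
\end{proof}

Lemmas \ref{lower} and \ref{upper} give
\[
cR^{p-2}\le C(C_1\log R+1)\qquad\text{for all }R\ge2 .
\]
This is impossible for $p\ge4$, and the theorem is proved.
\end{proof}

\begin{Cor}\label{spaceform}
No closed, geodesically complete pseudo-Riemannian manifold of signature $(4,2)$ or $(8,6)$ has constant non-zero sectional curvature.
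\end{Cor}

\begin{proof}
For negative curvature, this follows from Theorems \ref{main} and \ref{main2}. For positive curvature, we reverse the sign of the metric and obtain a compact quotient of $\bH^{2,4}$ or $\bH^{6,8}$. These do not exist by \cite{CM,Wo}.
\end{proof}

\begin{Cor}
Let $p,q\ge1$ with $p+q\le9$ or $p-q\le2$. Then $\bH^{p,q}$ has a compact quotient if and only if $(p,q)$ is $(2m,1)$, $(4m,3)$ or $(8,7)$.
\end{Cor}

\begin{proof}
The quotients in the list are constructed in \cite{Ku,KY}. Conversely, a compact quotient requires $p>q$ and the condition \eqref{KMT}. In the given range, the only pairs outside the list which satisfy both requirements are $(4,2)$ and $(8,6)$.
\end{proof}

\begin{remark}
Our arguments stop at $p-q=2$. For $p-q\ge3$, the orthogonal complement of a spacelike vector has signature $(p-1,n)$ with $p-1>n$, and the proof of Lemma \ref{parity} no longer applies. We also make no claim about closed manifolds of constant curvature which are not geodesically complete.
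\end{remark}

Finally, the theorem restricts the size of Anosov subgroups.

\begin{Prop}
Let $n\ge3$ be odd. Every $n$-Anosov subgroup of $\OO(n+1,n)$ has virtual cohomological dimension at most $n$.
\end{Prop}

\begin{proof}
By Lemma \ref{elementary}(ii), such a group acts properly discontinuously on $\bH^{n+1,n-1}\cong\bR^{n+1}\times S^{n-1}$. It is virtually torsion-free by Selberg's lemma. By \cite{Ko1}, its virtual cohomological dimension is then at most $n+1$, with equality if and only if the action is cocompact. Equality is excluded by Theorem \ref{main2}.
\end{proof}

\begin{thebibliography}{GGKW}

\bibitem[Be]{Be} Y.~Benoist, \emph{Actions propres sur les espaces homog\`enes r\'eductifs}, Ann. of Math. \textbf{144} (1996).

\bibitem[BL]{BL} Y.~Benoist, F.~Labourie, \emph{Sur les espaces homog\`enes mod\`eles de vari\'et\'es compactes}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[BPS]{BPS} J.~Bochi, R.~Potrie, A.~Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. \textbf{21} (2019).

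\bibitem[Br]{Br} R.~L.~Bryant, \emph{Metrics with exceptional holonomy}, Ann. of Math. \textbf{126} (1987).

\bibitem[CM]{CM} E.~Calabi, L.~Markus, \emph{Relativistic space forms}, Ann. of Math. \textbf{75} (1962).

\bibitem[DGK]{DGK} J.~Danciger, F.~Gu\'eritaud, F.~Kassel, \emph{Convex cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata \textbf{192} (2018).

\bibitem[Gr]{Gr} A.~Gray, \emph{Almost complex submanifolds of the six sphere}, Proc. Amer. Math. Soc. \textbf{20} (1969).

\bibitem[GGKW]{GGKW} F.~Gu\'eritaud, O.~Guichard, F.~Kassel, A.~Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. \textbf{21} (2017).

\bibitem[Ha]{Ha} F.~R.~Harvey, \emph{Spinors and calibrations}, Academic Press, 1990.

\bibitem[KLP]{KLP} M.~Kapovich, B.~Leeb, J.~Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. \textbf{22} (2018).

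\bibitem[KMT]{KMT} F.~Kassel, Y.~Morita, N.~Tholozan, \emph{Compact quotients of homogeneous spaces and homotopy theory of sphere bundles}, preprint.

\bibitem[KT]{KT} F.~Kassel, N.~Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, preprint, 2024.

\bibitem[Ka]{Ka} I.~Kath, \emph{$G^*_{2(2)}$-structures on pseudo-Riemannian manifolds}, J. Geom. Phys. \textbf{27} (1998).

\bibitem[Ko1]{Ko1} T.~Kobayashi, \emph{Proper action on a homogeneous space of reductive type}, Math. Ann. \textbf{285} (1989).

\bibitem[Ko2]{Ko2} T.~Kobayashi, \emph{Discontinuous groups for non-Riemannian homogeneous spaces}, in: Mathematics unlimited -- 2001 and beyond, Springer, 2001.

\bibitem[KO]{KO} T.~Kobayashi, K.~Ono, \emph{Note on Hirzebruch's proportionality principle}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{37} (1990).

\bibitem[KY]{KY} T.~Kobayashi, T.~Yoshino, \emph{Compact Clifford--Klein forms of symmetric spaces -- revisited}, Pure Appl. Math. Q. \textbf{1} (2005).

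\bibitem[Ku]{Ku} R.~S.~Kulkarni, \emph{Proper actions and pseudo-Riemannian space forms}, Adv. Math. \textbf{40} (1981).

\bibitem[Me]{Me} J.~G.~Mealy, \emph{Calibrations on semi-Riemannian manifolds}, PhD thesis, Rice University, 1989.

\bibitem[Mo]{Mo} Y.~Morita, \emph{A cohomological obstruction to the existence of compact Clifford--Klein forms}, Selecta Math. \textbf{23} (2017).

\bibitem[PSW]{PSW} M.~B.~Pozzetti, A.~Sambarino, A.~Wienhard, \emph{Anosov representations with Lipschitz limit set}, Geom. Topol. \textbf{27} (2023).

\bibitem[SS]{SS} L.~Sch\"afer, F.~Schulte-Hengesbach, \emph{Nearly pseudo-K\"ahler and nearly para-K\"ahler six-manifolds}, arXiv:0912.3271.

\bibitem[SST]{SST} A.~Seppi, G.~Smith, J.~Toulisse, \emph{On complete maximal submanifolds in pseudo-hyperbolic space}, arXiv:2305.15103.

\bibitem[Th]{Th} N.~Tholozan, \emph{Volume and non-existence of compact Clifford--Klein forms}, arXiv:1511.09448.

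\bibitem[Wo]{Wo} J.~A.~Wolf, \emph{The Clifford--Klein space forms of indefinite metric}, Ann. of Math. \textbf{75} (1962).

\end{thebibliography}

\end{document}
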